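\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\ot{\otimes}
\def\va{\varepsilon}
\def\ra{\rightarrow}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\id{{\rm id}}

\begin{document}
\title[Semiprime smash products]{Semiprime smash products for Kac algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This note solves the semiprime smash product problem of Cohen and Fischman for every finite dimensional Kac algebra, with no hypothesis on the algebra being acted on, and shows that such actions preserve the prime and Jacobson radicals. It also gives the optimal bound in the Bergman--Isaacs nilpotence theorem for all finite groups in characteristic zero.
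\end{abstract}
\maketitle

\section{Introduction and Preliminaries}

One of the oldest problems on actions of Hopf algebras is the semiprime smash product problem of Cohen and Fischman \cite{cf}; see also \cite[Section 7.4]{mo}. It asks whether, for $H$ a finite dimensional semisimple Hopf algebra and $A$ an $H$-module algebra,
\begin{equation}\label{cfp}
A \mbox{ is semiprime}\quad\Longrightarrow\quad A\# H \mbox{ is semiprime.}
\end{equation}
For group algebras this is a theorem of Fisher and Montgomery \cite{fm}, and for their duals it is due to Cohen and Montgomery \cite{cm}. Montgomery and Schneider \cite{ms} treated semisolvable Hopf algebras, which are built from these two kinds by extensions. The results that allow a general $H$ restrict $A$ instead. Lomp \cite{lo} considered commutative $A$, Linchenko and Montgomery \cite{lm} proved (\ref{cfp}) when $A$ satisfies a polynomial identity, and Skryabin and Van Oystaeyen \cite{svo} proved it when $A$ is right noetherian.

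A related problem comes from the theorem of Bergman and Isaacs \cite{bi}. If a group $G$ of order $n$ acts on a ring $R$ without $n$-torsion and $R^G$ is nilpotent, then $R$ is nilpotent. When $R^G=0$, they showed that $R^n=0$ if $G$ is solvable, but their bound for an arbitrary group is much larger. Bahturin and Linchenko \cite{bl} showed that the Hopf algebra version of this theorem can hold only for semisimple $H$, leaving open whether it does hold for all such $H$.

We solve both problems for Kac algebras, that is, for finite dimensional Hopf $C^*$-algebras, and for their forms over fields of characteristic zero. No condition is placed on $A$, and $H$ need not be built from groups. We first establish a pigeonhole principle for tensor products of $H$-modules. In Section \ref{semiprime} it yields the Bergman--Isaacs theorem with the optimal bound, which to our knowledge is new even for groups, and then (\ref{cfp}). In Section \ref{jacobson} it yields Clifford's theorem and the stability of the Jacobson radical. We do not prove (\ref{cfp}) for all semisimple Hopf algebras. Positive characteristic is not covered, and in characteristic zero the remaining case is that of a semisimple Hopf algebra with no Kac form. We know of no such Hopf algebra.

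The method is to play the integral in $H$ against the integral in $H^*$. Beattie, Bulacu and Torrecillas \cite{bbt} also use both integrals in their work on Radford's $S^4$ formula. Their starting point is that an integral in $H^*$ carries an integral in $H$ to a scalar, and they go on to characterize when the former is a trace. Here the integral in $H$ supplies a family of commuting idempotents, and the integral in $H^*$ averages them. The averaging formula is a case of the Markov property familiar from Jones' basic construction \cite{jo}. The passage from a pigeonhole principle to nilpotence follows the classical argument for graded rings \cite{cr}.

\subsection{Preliminaries: Integrals and Kac algebras}
The base field $k$ has characteristic zero, and $H$ is a Hopf algebra of finite dimension $n$ with antipode $S$. We write $\Delta(h)=h_1\ot h_2$, and $\Delta^{(r)}:H\ra H^{\ot(r+1)}$ for the iterated comultiplication, with $\Delta^{(0)}=\id$. Algebras have an identity unless we say otherwise. Our general reference is \cite{mo}.

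Suppose that $H$ is semisimple. Then there is a unique $t\in H$ with $\va(t)=1$ and $ht=th=\va(h)t$ for all $h\in H$. It is a central idempotent, and $tV=V^H$ is the space of invariants in any left $H$-module $V$. The definition gives at once
\begin{equation}\label{tt}
(t\ot 1)\Delta(t)=t\ot t=\Delta(t)(t\ot 1).
\end{equation}
By the theorems of Larson and Radford \cite{lr1,lr2}, $H$ is also cosemisimple, and the trace of the regular representation is a two-sided integral in $H^*$; see \cite[Corollary 3.9]{bbt}. We normalize it by
\[
\lambda(h)=\frac1n\,{\rm Tr}(x\mapsto hx).
\]
Thus $\lambda(1)=1$ and $\lambda(h_1)h_2=\lambda(h)1$. Since $tH=kt$, we have
\begin{equation}\label{lt}
\lambda(t)=\frac1n\qquad\mbox{and}\qquad \lambda(t_1)t_2=\frac1n\,1.
\end{equation}

A \emph{Kac algebra} is a finite dimensional Hopf algebra over $\C$ with a $C^*$-algebra structure for which $\Delta$ is a $*$-homomorphism. It is semisimple, and its dual is again a Kac algebra \cite{kp}.

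\begin{definition}
We call $H$ \emph{unitarizable} if there are a subfield $k_0$ of $k$, a Hopf algebra $H_0$ over $k_0$ with $H\cong k\ot_{k_0}H_0$, and an embedding $k_0\ra\C$ for which $\C\ot_{k_0}H_0$ has the structure of a Kac algebra.
\end{definition}

If $H$ is unitarizable, then $H$ is semisimple and $H^*$ is unitarizable. Group algebras of finite groups are unitarizable, with $k_0=\Q$. So are all weakly group-theoretical semisimple Hopf algebras over $\C$, by \cite{ghr}. Whether every semisimple Hopf algebra over $\C$ is a Kac algebra is one of the questions collected in \cite{an}.

Finally, we recall two facts on smash products. If $A$ is a left $H$-module algebra, then $A\# H$ is a left $H^*$-module algebra by $f\cdot(a\# h)=a\# f(h_2)h_1$, and its algebra of invariants is $A$. The same is true for a crossed product $A\#_\sigma H$ with invertible cocycle $\sigma$. The duality theorem states that
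\begin{equation}\label{duality}
(A\#_\sigma H)\# H^*\cong M_n(A)
\end{equation}
as algebras; see \cite{bm} and \cite[Section 9.4]{mo}.

\subsection{A pigeonhole principle from integrals}
Let $H$ be semisimple and let $m\geq 1$. We think of $0,1,\dots,m$ as the places where a tensor with $m$ factors can be cut. For $0\leq i<j\leq m$, put
\[
p_{ij}=1^{\ot i}\ot\Delta^{(j-i-1)}(t)\ot 1^{\ot(m-j)}\in H^{\ot m}.
\]
On a tensor product of $m$ modules, $p_{ij}$ projects the block of factors $i+1,\dots,j$ onto its invariants. For a nonempty subset $F=\{i_0<\dots<i_r\}$ of $\{0,\dots,m\}$, put
\[
p_F=p_{i_0i_1}p_{i_1i_2}\cdots p_{i_{r-1}i_r},
\]
with $p_F=1$ if $r=0$. The factors of $p_F$ involve disjoint blocks, so $p_F$ is an idempotent.

Idempotents $p_{ij}$ with overlapping blocks need not commute. To get around this we adjoin one more tensor factor on the left, and define
\[
q_j=\Delta^{(j)}(t)\ot 1^{\ot(m-j)}\in H\ot H^{\ot m}\qquad(0\leq j\leq m).
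\]
Write $q_F=\prod_{j\in F}q_j$, and let
\[
E=\lambda\ot\id:\ H\ot H^{\ot m}\ra H^{\ot m}.
\]

\begin{lemma}\label{commute}
Let $H$ be semisimple and let $F=\{i_0<\dots<i_r\}\subseteq\{0,\dots,m\}$. Then the following statements hold:
\begin{itemize}
\item[i)] $q_0,\dots,q_m$ are commuting idempotents;
\item[ii)] $q_F=q_{i_0}(1\ot p_F)$;
\item[iii)] $E(q_F)=\frac1n\,p_F$.
\end{itemize}
\end{lemma}

\begin{proof}
i) Each $q_j$ is the image of $t$ under an algebra map, so it is idempotent. For $i<j$, apply the algebra map $\Delta^{(i)}\ot\Delta^{(j-i-1)}$ to (\ref{tt}) and tensor on the right with $1^{\ot(m-j)}$. This sends $t\ot1$ to $q_i$, sends $\Delta(t)$ to $q_j$, and sends $1\ot t$ to $1\ot p_{ij}$. Hence
\begin{equation}\label{qq}
q_iq_j=q_i(1\ot p_{ij})=q_jq_i .
\end{equation}

ii) This is clear for $r=0$. For $r>0$, put $F'=F\setminus\{i_0\}$. By induction and (\ref{qq}),
\[
q_F=q_{i_0}q_{i_1}(1\ot p_{F'})=q_{i_0}(1\ot p_{i_0i_1})(1\ot p_{F'})=q_{i_0}(1\ot p_F).
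\]

iii) By (\ref{lt}), $E(q_j)=\frac1n 1$ for every $j$. Also $E(y(1\ot p))=E(y)p$ for all $y\in H\ot H^{\ot m}$ and $p\in H^{\ot m}$. Now use ii).
\end{proof}

For $d\geq1$ set
\[
z_{m,d}=\sum_{|F|=d+1}p_F\ \in H^{\ot m},
\]
where $F$ runs over the subsets of $\{0,\dots,m\}$ with $d+1$ elements.

\begin{theorem}\label{inequality}
Let $H$ be a Kac algebra of dimension $n$. Then, in the $C^*$-algebra $H^{\ot m}$,
\[
z_{m,d}\ \geq\ (m+1-nd)\,1 .
\]
\end{theorem}

\begin{proof}
A central idempotent of a $C^*$-algebra is self-adjoint, so $t^*=t$. Since $\Delta$ is a $*$-homomorphism, the $q_j$ are self-adjoint. By Lemma \ref{commute} i) they generate a commutative $C^*$-algebra, which contains
\[
y=\sum_{|F|=d+1}q_F-\sum_{j=0}^m q_j+d\,1 .
\]
A character of this algebra sends each $q_j$ to $0$ or $1$. If it sends exactly $r$ of them to $1$, then it sends $y$ to $\binom{r}{d+1}-(r-d)$. This number is nonnegative. That is clear for $r\leq d$, and for $r>d$ a fixed $d$-element subset of an $r$-element set already lies in $r-d$ subsets with $d+1$ elements. Thus $y\geq0$.

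As a $C^*$-algebra, $H$ is a product of matrix algebras, and $\lambda$ is a combination of their traces with positive coefficients. So $E$ is a positive combination of partial traces, and therefore preserves positivity. By Lemma \ref{commute} iii) and $\lambda(1)=1$,
\[
0\leq nE(y)=z_{m,d}-(m+1)1+nd\,1 .\qedhere
\]
\end{proof}

The rest of the paper uses only the following algebraic consequence.

\begin{corollary}\label{pigeon}
Let $H$ be unitarizable of dimension $n$, and let $m\geq nd$. Then $z_{m,d}$ is invertible. Consequently, for any left $H$-modules $V_1,\dots,V_m$, the space $V_1\ot\cdots\ot V_m$ is spanned by tensors
\begin{equation}\label{span}
w'\ot w_1\ot\cdots\ot w_d\ot w'' ,
\end{equation}
where $0\leq i_0<\dots<i_d\leq m$, $\ w'\in V_1\ot\cdots\ot V_{i_0}$, $\ w''\in V_{i_d+1}\ot\cdots\ot V_m$, and
\[
w_s\in (V_{i_{s-1}+1}\ot\cdots\ot V_{i_s})^H\qquad(1\leq s\leq d).
\]
An empty tensor product is understood to be $k$.
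\end{corollary}

\begin{proof}
The integral $t$ lies in $H_0$, so $z_{m,d}\in H_0^{\ot m}$. Invertibility in a finite dimensional algebra is unaffected by extending the field, and over $\C$ we have $z_{m,d}\geq1$ by Theorem \ref{inequality}. So $z_{m,d}$ is invertible. For $W=V_1\ot\cdots\ot V_m$ it follows that $W=z_{m,d}W\subseteq\sum_F p_FW$. If $F=\{i_0<\dots<i_d\}$, then $p_FW$ is spanned by the tensors (\ref{span}).
\end{proof}

\begin{remark}
If $H$ is the algebra of functions on a group $G$, then modules are $G$-graded spaces. Corollary \ref{pigeon} then says that among the partial products $1,g_1,g_1g_2,\dots,g_1\cdots g_m$ some value occurs $d+1$ times. If $H$ is not commutative, the $p_{ij}$ have no common eigenbasis in general. For instance, if $V$ is a simple module of dimension $r>1$ over a Kac algebra, then $p_{02}p_{13}p_{02}=r^{-2}p_{02}\neq0$ on $V\ot V^*\ot V$.
\end{remark}

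\section{Semiprime smash products for Kac algebras}\label{semiprime}

In this section and the next, $H$ is a unitarizable Hopf algebra of dimension $n$. We start with the nilpotence theorem.

\begin{theorem}\label{bi}
Let $A$ be an $H$-module algebra, not necessarily with identity, and let $d\geq1$. Then $A^{nd}$ is contained in the ideal of $A$ generated by $(A^H)^d$. In particular, if $(A^H)^d=0$ then $A^{nd}=0$.
\end{theorem}

\begin{proof}
Apply Corollary \ref{pigeon} with $m=nd$ and $V_1=\dots=V_m=A$. Each multiplication map $A^{\ot r}\ra A$ is $H$-linear, so it sends invariants into $A^H$. Hence the product of a tensor (\ref{span}) lies in the ideal generated by $(A^H)^d$.
\end{proof}

\begin{corollary}\label{groups}
Let a group $G$ of order $n$ act by automorphisms on a ring $R$, not necessarily with identity, whose additive group is torsion-free. If $(R^G)^d=0$, then $R^{nd}=0$.
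\end{corollary}

\begin{proof}
The ring $R$ embeds in $\Q\ot R$, whose fixed ring is $\Q\ot R^G$. Apply Theorem \ref{bi} with $H=\Q G$.
\end{proof}

Bahturin and Linchenko \cite{bl} proved that the following are equivalent for a finite dimensional Hopf algebra $H$: there is an $N$ such that $A^N=0$ for every $H$-module algebra $A$ without identity having $A^H=0$; every $H$-module algebra whose invariants satisfy a polynomial identity satisfies one itself. Theorem \ref{bi} verifies the first condition with $N=n$, so we obtain the second.

\begin{corollary}
If $A$ is an $H$-module algebra and $A^H$ satisfies a polynomial identity, then so does $A$.
\end{corollary}

For the smash product problem we need a variant of Theorem \ref{bi} in which invariant elements are placed at the cuts.

\begin{lemma}\label{ideals}
Let $B$ be an $H$-module algebra, let $m=nd$, and let $I_0,\dots,I_m$ be ideals of $B^H$. Then
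\[
(BI_0B)(BI_1B)\cdots(BI_mB)\ \subseteq\sum_{0\leq i_0<\dots<i_d\leq m}B\,I_{i_0}I_{i_1}\cdots I_{i_d}\,B .
\]
In particular, if $I$ is an ideal of $B^H$ with $I^{d+1}=0$, then $(BIB)^{nd+1}=0$.
\end{lemma}

\begin{proof}
Fix $x_j\in I_j$ for $0\leq j\leq m$. For $i<j$ define $\mu_{ij}:B^{\ot(j-i)}\ra B$ by
\[
\mu_{ij}(b_{i+1}\ot\cdots\ot b_j)=b_{i+1}x_{i+1}b_{i+2}\cdots x_{j-1}b_j .
\]
As the $x_j$ are invariant, $\mu_{ij}$ is $H$-linear. We must show that $x_0\mu_{0m}(w)x_m$ lies in the right hand side for every $w\in B^{\ot m}$. By Corollary \ref{pigeon} we may assume that $w$ has the form (\ref{span}). Then $c_s=\mu_{i_{s-1}i_s}(w_s)$ belongs to $B^H$, and
\[
x_0\mu_{0m}(w)x_m\in B\,x_{i_0}c_1x_{i_1}c_2\cdots c_dx_{i_d}\,B\subseteq B\,I_{i_0}I_{i_1}\cdots I_{i_d}\,B.\qedhere
\]
\end{proof}

An $H$-module algebra is \emph{$H$-semiprime} if it has no nonzero nilpotent $H$-stable ideal. It is \emph{$H$-prime} if it is nonzero and products of nonzero $H$-stable ideals are nonzero. We can now prove our main theorem.

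\begin{theorem}\label{main}
Let $H$ be a unitarizable Hopf algebra, for example a Kac algebra, and let $A$ be any $H$-module algebra. The following are equivalent:
\begin{itemize}
\item[i)] $A$ is $H$-semiprime;
\item[ii)] $A$ is semiprime;
\item[iii)] $A\# H$ is semiprime.
\end{itemize}
Moreover, every crossed product $A\#_\sigma H$ of a semiprime algebra $A$ with $H$, with $\sigma$ invertible, is semiprime.
\end{theorem}

\begin{proof}
Assume i), and let $I$ be an ideal of $A$ with $I^2=0$. The unitarizable Hopf algebra $H^*$ acts on $B=A\# H$ with invariants $A$. By Lemma \ref{ideals}, $(BIB)^{n+1}=0$. The ideal $BIB\cap A$ of $A$ is therefore nilpotent. It is $H$-stable, because $h\cdot a=h_1aS(h_2)$ in $B$. So it is zero, and hence $I=0$. This proves ii).

Next let $A$ be semiprime, let $B=A\#_\sigma H$, and let $I$ be an ideal of $B$ with $I^2=0$. The Hopf algebra $H\cong H^{**}$ acts on $B\# H^*$ with invariants $B$. By Lemma \ref{ideals}, $I$ generates a nilpotent ideal of $B\# H^*$. But $B\# H^*\cong M_n(A)$ by (\ref{duality}), and this algebra is semiprime. So $I=0$. This proves the last assertion, and for trivial $\sigma$ it shows that ii) implies iii).

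Finally, a nilpotent $H$-stable ideal $I$ of $A$ gives a nilpotent ideal $I\# H$ of $A\# H$. Thus iii) implies i).
\end{proof}

We write $P(A)$ for the prime radical of $A$, the smallest ideal with semiprime quotient.

\begin{corollary}\label{prime}
For any $H$-module algebra $A$, the ideal $P(A)$ is $H$-stable and $P(A\# H)=P(A)\# H$.
\end{corollary}

\begin{proof}
Let $K$ be the largest $H$-stable ideal contained in $P(A)$. An $H$-stable ideal that is nilpotent modulo $K$ lies in $P(A)$, hence in $K$. So $A/K$ is $H$-semiprime, and it is semiprime by Theorem \ref{main}. Therefore $K=P(A)$.

Since $(A/K)\# H$ is semiprime, $P(A\# H)\subseteq K\# H$. For the other inclusion, put $L=P(A\# H)\cap A$, an $H$-stable ideal of $A$. If an $H$-stable ideal $I$ is nilpotent modulo $L$, then $I\# H$ is nilpotent modulo $P(A\# H)$, so $I\subseteq L$. Hence $A/L$ is $H$-semiprime, and so semiprime. Thus $K\subseteq L$, and $K\# H\subseteq P(A\# H)$.
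\end{proof}

\begin{corollary}\label{minimal}
An $H$-prime $H$-module algebra $A$ is semiprime and has at most $n$ minimal prime ideals.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, $A$ is semiprime. Call a family of nonzero ideals of $A$ orthogonal if the product of any two different members is zero. Suppose that $I_0,\dots,I_n$ is orthogonal, and put $B=A\# H$. By Lemma \ref{ideals}, applied to $H^*$ with $d=1$, the product of the nonzero $H$-stable ideals $BI_jB\cap A$ is zero. This is impossible, so an orthogonal family has at most $n$ members.

Let $I_1,\dots,I_r$ be an orthogonal family with $r$ as large as possible, and let $P_j$ be the annihilator of $I_j$. Left and right annihilators of ideals agree, since $A$ is semiprime. The intersection of the $P_j$ is zero, for otherwise it could be added to the family. Suppose that $U,U'$ are ideals not contained in $P_j$ with $UU'\subseteq P_j$. Then $UI_j$ and $U'I_j$ are nonzero ideals inside $I_j$ whose product is zero, and replacing $I_j$ by these two gives a larger family. So each $P_j$ is prime. Since $P_1\cdots P_r=0$, every minimal prime is one of the $P_j$.
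\end{proof}

As functions of $n$ and $d$, the bounds above cannot be lowered.

\begin{example}
Let $G$ be cyclic of order $n\geq2$, and let a generator act on $A=x\C[x]/(x^{nd})$ by $x\mapsto\zeta x$, where $\zeta$ is a primitive $n$th root of unity. Then $A^G$ is spanned by the powers of $x^n$, so $(A^G)^d=0$, while $A^{nd-1}\neq0$. Thus the exponent in Theorem \ref{bi} and Corollary \ref{groups} is optimal. For any group $G$ of order $n$, the algebra of functions on $G$ with the translation action is $\C G$-prime and has $n$ minimal primes. Thus the bound in Corollary \ref{minimal} is attained too. \qed
\end{example}

\section{Simple modules and the Jacobson radical}\label{jacobson}

Alongside (\ref{cfp}) stands the question of whether a semisimple Hopf algebra acting on $A$ must preserve the Jacobson radical $J(A)$. Linchenko, Montgomery and Small \cite{lms} proved that in characteristic zero it does, provided $A$ satisfies a polynomial identity and is affine or algebraic. For a group action the answer is evident, since twisting a simple module by an automorphism gives a simple module. For a Hopf algebra one has to twist by comodules of dimension greater than one, and it is not clear beforehand that the result even has finite length. We show that for unitarizable $H$ it is semisimple.

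Let $A$ be an $H$-module algebra. In this section a comodule is a finite dimensional right $H$-comodule, with coaction $x\mapsto x_0\ot x_1$. For a left $A$-module $V$ and a comodule $X$, we make $V\ot X$ into a left $A$-module by
\begin{equation}\label{twist}
a(v\ot x)=(x_1\cdot a)v\ot x_0 .
\end{equation}
This construction is exact in $V$ and functorial in $X$. Moreover $V\ot k=V$ and $(V\ot X)\ot Y=V\ot(X\ot Y)$ as $A$-modules. Comodules are left $H^*$-modules, with the same tensor product, and their $H^*$-invariants are their coinvariants.

\begin{lemma}\label{basic}
Let $V,V'$ be left $A$-modules and let $X$ be a comodule with basis $\{x^{(i)}\}$. Let $X^*$ be the dual comodule, with dual basis $\{\xi^{(i)}\}$.
\begin{itemize}
\item[i)] If $V$ is finitely generated, then so is $V\ot X$.
\item[ii)] If $f:V\ot X\ra V'$ is $A$-linear and nonzero, then so is the map
\[
V\ra V'\ot X^*,\qquad v\mapsto\sum_i f(v\ot x^{(i)})\ot\xi^{(i)}.
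\]
\end{itemize}
\end{lemma}

\begin{proof}
i) By (\ref{twist}),
\[
(S(x_1)\cdot a)(v\ot x_0)=(x_1S(x_2)\cdot a)v\ot x_0=av\ot x.
\]
So if elements $v_j$ generate $V$, then the $v_j\ot x^{(i)}$ generate $V\ot X$.

ii) The element $\sum_i x^{(i)}\ot\xi^{(i)}$ of $X\ot X^*$ is coinvariant, so tensoring with it is an $A$-linear map $V\ra V\ot X\ot X^*$. The map in question is its composite with $f\ot\id$, and it is clearly nonzero.
\end{proof}

The pigeonhole principle enters through the next lemma.

\begin{lemma}\label{chain}
Let $V_0,\dots,V_n$ be simple left $A$-modules, let $X_1,\dots,X_n$ be comodules, and let $f_j:V_{j-1}\ot X_j\ra V_j$ be surjective $A$-linear maps for $1\leq j\leq n$. Then at least one $f_j$ has an $A$-linear section.
\end{lemma}

\begin{proof}
For $i\leq j$ define $F_{ij}:V_i\ot X_{i+1}\ot\cdots\ot X_j\ra V_j$ by $F_{ii}=\id$ and
\[
F_{ij}=f_j\circ(F_{i,j-1}\ot\id).
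\]
These maps are $A$-linear and surjective, so $F_{0n}\neq0$. Apply Corollary \ref{pigeon} to the $H^*$-modules $X_1,\dots,X_n$, with $d=1$. It gives $i<j$ and a coinvariant element $w\in X_{i+1}\ot\cdots\ot X_j$ such that
\[
0\neq F_{0n}(v\ot w'\ot w\ot w'')=F_{jn}\bigl(F_{ij}(F_{0i}(v\ot w')\ot w)\ot w''\bigr)
\]
for some $v$, $w'$ and $w''$. Hence the map
\[
g:V_i\ra V_j,\qquad g(u)=F_{ij}(u\ot w),
\]
is nonzero. It is $A$-linear because $w$ is coinvariant, so it is an isomorphism by Schur's lemma. Now $g=f_j\circ g'$, where $g'(u)=(F_{i,j-1}\ot\id)(u\ot w)$ is also $A$-linear. Thus $g'\circ g^{-1}$ is a section of $f_j$.
\end{proof}

\begin{theorem}\label{clifford}
Let $H$ be unitarizable and let $A$ be any $H$-module algebra. For every simple left $A$-module $V$ and every comodule $X$, the $A$-module $V\ot X$ is semisimple of finite length.
\end{theorem}

\begin{proof}
By Lemma \ref{basic} i) it is enough to prove semisimplicity. Call a simple module $V$ bad if $V\ot X$ fails to be semisimple for some comodule $X$.

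Suppose that $V$ is bad, and choose such an $X$. The socle of $V\ot X$ is a proper submodule of a finitely generated module, so it lies in a maximal submodule. Let $f:V\ot X\ra V'$ be the quotient map. Then $V'$ is simple, and $f$ has no section, since it kills every simple submodule.

We claim that $V'$ is bad. By Lemma \ref{basic} ii), the simple module $V$ embeds in $V'\ot X^*$. So $V\ot X$ embeds in $V'\ot(X^*\ot X)$, and the latter module cannot be semisimple. This proves the claim.

Starting from one bad module and repeating the construction $n$ times, we obtain maps $f_1,\dots,f_n$ as in Lemma \ref{chain}, none of which has a section. Hence there are no bad modules.
\end{proof}

\begin{corollary}\label{radical}
Let $H$ be unitarizable and let $A$ be any $H$-module algebra. Then:
\begin{itemize}
\item[i)] for every simple $A$-module $V$, the induced module $(A\# H)\ot_AV$ is semisimple of finite length, both over $A$ and over $A\# H$;
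\item[ii)] every simple $A\# H$-module is semisimple of finite length over $A$;
\item[iii)] $J(A)$ is $H$-stable, and $J(A\# H)=J(A)\# H$.
\end{itemize}
\end{corollary}

\begin{proof}
Put $B=A\# H$. It is free as a left and as a right $A$-module on any basis $\{e_i\}$ of $H$, and in $B$ we have
\begin{equation}\label{ah}
ah=h_2\,(S^{-1}(h_1)\cdot a)\qquad(a\in A,\ h\in H).
\end{equation}
Let $X$ be the space $H$ with the coaction $h\mapsto h_2\ot S^{-1}(h_1)$.

i) By (\ref{ah}), $v\ot h\mapsto h\ot v$ is an isomorphism of $A$-modules from $V\ot X$ to $B\ot_AV$. So the assertion over $A$ is Theorem \ref{clifford}. Since $H$ is semisimple, a $B$-submodule that is a direct summand over $A$ is a direct summand over $B$; this is the Maschke theorem of \cite{cf}. The assertion over $B$ follows.

ii) A simple $B$-module $M$ is finitely generated over $A$, so there is a surjection $\pi:M\ra V$ onto a simple $A$-module. By (\ref{ah}), the map $M\ot X\ra V$ given by $u\ot h\mapsto\pi(hu)$ is $A$-linear. Lemma \ref{basic} ii) gives a nonzero $A$-linear map $M\ra V\ot X^*$ with kernel $\{u\in M:\pi(Hu)=0\}$. This kernel is also $H$-stable, so it is zero. Now apply Theorem \ref{clifford}.

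iii) Let $a\in J(A)$, let $V$ be a simple $A$-module, and regard $H$ as a comodule through $\Delta$. By Theorem \ref{clifford}, $a$ annihilates $V\ot H$. Thus $(h_2\cdot a)v\ot h_1=0$ for all $h\in H$ and $v\in V$. Applying $\id\ot\va$ shows that $h\cdot a$ annihilates $V$. Hence $J(A)$ is $H$-stable.

By ii), $J(A)$ annihilates every simple $B$-module, so $J(A)\# H\subseteq J(B)$. Conversely, let $b=\sum_i e_ia_i\in J(B)$ with $a_i\in A$. By i), for every simple $A$-module $V$ and every $v\in V$,
\[
0=b(1\ot v)=\sum_i e_i\ot a_iv\quad\mbox{in } B\ot_AV.
\]
So each $a_i$ lies in $J(A)$. Since $J(A)$ is $H$-stable, $b\in J(A)\# H$.
\end{proof}

We close with a word on what is needed to go further.

\begin{remark}
The $C^*$-structure was used only in Theorem \ref{inequality}. Let $H$ be semisimple and cosemisimple over an arbitrary field. Suppose that, for some $m$, the idempotents $p_{ij}$ generate $H^{\ot m}$ as a right ideal, and that the same holds for $H^*$. Then the spanning statement of Corollary \ref{pigeon} holds for $d=1$ and this $m$. The proofs of Theorems \ref{main} and \ref{clifford} and of Corollaries \ref{prime} and \ref{radical} go through, with $m$ in place of $n$ as the number of tensor factors. For a given $H$ and $m$ this condition is a finite problem in linear algebra. We do not know whether it holds for every semisimple and cosemisimple Hopf algebra.
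\end{remark}

\end{document}
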